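\documentclass[reqno,12pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Bil}{Bil}

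\title{Solvable number fields with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite solvable group. We show that the Brauer--Manin obstruction is the only obstruction to finding a $G$-extension of a number field with prescribed behaviour at finitely many places, and with all other ramification restricted in both type and location. The types may be restricted to any stable set which generates each term of an abelian normal series of $G$. The primes may be restricted to any set of positive upper density among the primes of norm $1$ modulo an integer depending only on $|G|$. This proves the strong Grunwald conjecture of Loughran and Santens for such sets of types. The result holds for all embedding problems with solvable kernel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Grunwald problem asks which local extensions, given at finitely many places of a number field $k$, come from a global extension with a given Galois group $G$. One expects the only obstruction to be the Brauer--Manin obstruction on the stack $BG$. For abelian groups this is the Grunwald--Wang theorem. Further cases are due to Neukirch \cite{Neu}, Harari \cite{Har07} and Harpaz and Wittenberg \cite{HW}, and Demeio \cite{Dem} has recently proved it for all solvable groups.

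The Grunwald problem imposes nothing at the remaining places, whereas the main term in Malle's conjecture is governed by the ramification there. This led Loughran and Santens to the \emph{strong Grunwald conjecture} \cite[Conj.~8.6]{LS2}, a qualitative form of their conjectures on the leading constant. It predicts that all the remaining ramification can be restricted to any given generating set of conjugacy classes, again up to a Brauer--Manin obstruction. Tavernier \cite{Tav} proved this for abelian groups by counting.

In this paper we prove the conjecture for every solvable group, for a large class of sets of ramification types. We also show that the ramified primes can be confined to an arbitrary set of positive density satisfying a congruence condition. This set need not be defined by splitting conditions. Our theorem contains Tavernier's approximation theorem and Demeio's solution of the Grunwald problem, and its proof uses neither.

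\subsection{Restricting the type and the location of ramification}

Write $\Gamma=\Gamma_k$ for the absolute Galois group, $\Gamma_v$ for a decomposition group at $v$, and $G(-1)=\Hom(\widehat{\ZZ}(1),G)$. We fix a generator $\zeta$ of $\widehat{\ZZ}(1)$, which identifies the set $G(-1)$ with $G$. At a finite place $v$ not dividing $|G|$, a homomorphism $\Gamma_v\to G$ restricts on tame inertia to an element of $G(-1)$, its \emph{ramification type}. Let $R\subseteq G(-1)$ be stable under conjugation and under $\Gamma$.

\begin{defi}
The set $R$ is \emph{layered} if there are normal subgroups $G=G_0\supset G_1\supset\dots\supset G_r=1$ with abelian quotients $G_i/G_{i+1}$ such that $R\cap G_i$ generates $G_i$ for every $i$.
\end{defi}

\noindent For abelian $G$ this just says that $R$ generates $G$. In any solvable group the elements of prime power order form a layered set, and so does any stable set with an element in $G_i\smallsetminus G_{i+1}$ for each step of a chief series.

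Let $\cP$ be a set of finite places. For $v\in\cP$ not dividing $|G|$, let $W_v$ be the set of homomorphisms $\Gamma_v\to G$ with ramification type in $R\cup\{1\}$. At the other finite places let $W_v$ be the set of unramified homomorphisms. Let $BG[\mathbb A_k]_{R,\cP}$ be the restricted product, with respect to the $W_v$, of the sets $\Hom(\Gamma_v,G)$ modulo conjugation. Let $\Br_{R,\cP}$ be the group of classes in $\Br BG=H^2(G\times\Gamma,\bar k^\times)$ which vanish on $W_v$ for almost all $v$.

\begin{thm}\label{main}
For every $n$ there is a power $M$ of $n$ with the following property. Let $G$ be a solvable group of order $n$, let $k$ be a number field and let $R\subseteq G(-1)$ be layered. Let $\cP$ be a set of places whose members of norm $1$ modulo $M$ have positive upper density. Then the surjective homomorphisms $\Gamma\to G$ are dense in
\[BG[\mathbb A_k]_{R,\cP}^{\Br_{R,\cP}}.\]
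\end{thm}

\noindent When $\cP$ consists of all finite places, $\Br_{R,\cP}$ is the partially unramified Brauer group by \cite[Thm.~7.4]{LS1}. Theorem \ref{main} is then \cite[Conj.~8.6]{LS2} for the pair $(G,R)$.

\subsection{Embedding problems}

Let $L/k$ be finite Galois and let
\[1\to G\to\cE\to\Gal(L/k)\to1\]
be an exact sequence of finite groups. A \emph{solution} is a lift $\Gamma\to\cE$ of the canonical map. Local solutions are defined likewise and are taken up to conjugation by $G$. The group $\widetilde\cE=\cE\times_{\Gal(L/k)}\Gamma$ acts on $G(-1)$, and classes in $H^2(\widetilde\cE,\bar k^\times)$ can be evaluated at local solutions (compare \cite{PS}). We now require $R$ to be $\widetilde\cE$-stable and the $G_i$ to be normal in $\cE$. We define $W_v$, for finite $v$ unramified in $L$, and $\Br_{R,\cP}\subseteq H^2(\widetilde\cE,\bar k^\times)$ as before.

\begin{thm}\label{embedding}
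Let $|G|=n$, let $M$ be as in Theorem \ref{main} and let $R$ be layered. Suppose that the members of $\cP$ which split completely in $L(\mu_M)$ have positive upper density. Let $T$ be a finite set of places containing those dividing $n\infty$ and those ramified in $L$. Let $(\varphi_v)_v$ be local solutions, with $\varphi_v\in W_v$ for $v\notin T$, such that
\[\sum_v\inv_v\alpha(\varphi_v)=0\qquad\text{for all }\alpha\in\Br_{R,\cP}.\]
Then there is a surjective solution which induces $\varphi_v$ for $v\in T$ and lies in $W_v$ for $v\notin T$.
\end{thm}

\noindent Theorem \ref{main} is the case $L=k$. Split sequences give the analogue for finite solvable group schemes.

\subsection{Application to the inverse Galois problem}

The trivial homomorphism is never obstructed. We thus obtain a version of Shafarevich's theorem with restricted ramification, in which the Brauer group does not appear.

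\begin{cor}\label{shaf}
Let $G$, $k$, $R$ and $\cP$ be as in Theorem \ref{main}.
\begin{enumerate}
\item There is a tame $G$-extension of $k$ which is unramified outside $\cP$, has all its ramification types in $R\cup\{1\}$, and is completely split at any given finite set of places.
\item There is a finite set of places $T_0$ such that any $\varphi_v\in W_v$, given at finitely many places outside $T_0$, are induced by such an extension which is completely split at $T_0$.
\end{enumerate}
\end{cor}

\noindent For abelian modules, Grunwald--Wang theorems with ramification in suitable sets of small density were proved by Ivanov \cite{Iva}.

\subsection{Examples}

\begin{exa}
Let $\cP$ be the set of primes $p$ for which $p\sqrt2$ has fractional part less than $1/100$. By Vinogradov's equidistribution theorem, $\cP$ has positive density in every progression $1 \bmod M$. Hence every finite solvable group is the Galois group of an extension of $\QQ$ which is ramified only in $\cP$ and whose inertia groups have prime power order.
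\end{exa}

\begin{exa}
The obstruction depends on $\cP$. Take $G=\ZZ/2\ZZ$, $k=\QQ$ and $\cP=\{p\equiv1\bmod 5\}$. Then $5$ splits in every quadratic field whose discriminant is supported on $\cP$. The class responsible is $\chi\mapsto(\chi,5)$, which lies in $\Br_{R,\cP}$.
\end{exa}

\begin{exa}
We do not treat generating sets which are not layered, and some of these lead to open problems on class groups. Let $\ell$ be an odd prime, let $G=(\ZZ/\ell\ZZ)^r\rtimes\{\pm1\}$ and let $R$ be the set of involutions. The strong Grunwald conjecture for these pairs would give quadratic fields whose class groups have arbitrarily large $\ell$-rank.
\end{exa}

\subsection{Structure}

We lift through one abelian layer at a time. A surjection $\Gamma\to E$ has an invariant in the dual of $H^3(E,\mu_N)$, taken relative to the local conditions, and this invariant controls the obstructions in all later layers. The heart of the paper is Theorem \ref{step}. It says that in lifting through one layer we can prescribe the whole invariant of the lift, and this allows the induction to continue.

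In \S2 we extract what we need from the density hypothesis, and in \S3 we define the invariant. In \S4 we construct lifts with cyclic decomposition groups at the new primes and with part of the invariant prescribed. In \S5 we prescribe the rest, and \S6 contains the proofs of the results above.

The invariant is Kim's arithmetic Chern--Simons action \cite{Kim}; see also the orientations of Sawin and Wood \cite{SW}. The idea of handling an obstruction in $H^3$ by taking differences is central to \cite{Dem}, where the third difference is computed by R\'edei symbols. We use duality and the cross-effects of Eilenberg and Mac Lane \cite{EM} instead. The condition at the new primes goes back to Scholz. Their construction in Proposition \ref{parallel} adapts arguments of Shafarevich and Neukirch \cite[Ch.~IX]{NSW} and the doubling method of \cite{KLR}.

\subsection{Notation}

We keep the hypotheses of Theorem \ref{embedding} and assume $n>1$.
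\begin{itemize}
\item A \emph{level} is a power $N>1$ of $n$. The levels used below are bounded in terms of $n$ alone, and $M$ is the cube of the largest.
\item We identify $\mu_N$ with $\frac1N\ZZ/\ZZ$ using $\zeta$, and write it additively. A cochain or class at level $N$ is one with coefficients in $\mu_N$. We also regard it at every higher level.
\item Cochains are continuous and normalised. A cochain \emph{vanishes on} a subgroup if its restriction is the zero cochain. For a $2$-cochain $\kappa$ we put $[\kappa](g,h)=\kappa(g,h)-\kappa(h,g)$.
\item If $Z$ is killed by $N$, then $Z^*=\Hom(Z,\mu_N)$ and $\Bil(Z)=\Hom(Z\otimes Z,\mu_N)$.
\item A \emph{functional} is a homomorphism to $\QQ/\ZZ$.
\item $\Pi_T$ is the Galois group of the maximal extension of $k$ unramified outside $T$.
\end{itemize}

\section{Auxiliary primes}

\subsection{Frobenius elements}

Let $\cQ$ be a set of places of a number field $K$. Consider the set of $\gamma\in\Gamma_K$ such that, for each finite Galois $F/K$, the element $\gamma|_F$ is a Frobenius at infinitely many members of $\cQ$. This set is closed. Let $\Fr(\cQ)$ be the support of the restriction of Haar measure to it. By Chebotarev's theorem the measure of $\Fr(\cQ)$ is at least the upper density of $\cQ$. The formation of $\Fr$ commutes with finite unions. Regularity of Haar measure gives the following.
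\begin{equation}\label{dense}
\parbox{0.86\textwidth}{If an open set meets $\Fr(\cQ)$ and $D\ge1$, then it contains a coset $\gamma\Gamma_F$, with $F$ finite Galois, in which $\Fr(\cQ)$ has relative measure greater than $1-1/D$. In particular, $\Fr(\cQ)$ meets every subcoset of index at most $D$.}
\end{equation}

Let $\cP_0$ be the set of members of $\cP$ which do not divide $n$ and split completely in $L(\mu_M)$, and put $\cF=\Fr(\cP_0)$. The closed subgroup generated by $\cF$ is open and normal. Its fixed field $K_0$ contains $L(\mu_M)$. Put $\Gamma_0=\Gal(K_0/k)$.

\begin{defi}
A finite Galois extension $K/k$ containing $K_0$ is \emph{ample} if $\cF\cap\Gamma_K$ topologically generates $\Gamma_K$.
\end{defi}

\noindent Thus $K_0$ is ample. The property passes to extensions ramified at sufficiently large primes.

\begin{lem}\label{ample}
Let $K$ be ample and $D\ge1$. There is a finite set of places $\Sigma$ with the following property. If $K'\supseteq K$ is Galois over $k$, $[K':K]\le D$, and $\Gal(K'/K)$ is generated by inertia groups at places outside $\Sigma$, then $K'$ is ample.
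\end{lem}

\begin{proof}
Choose $\gamma_0\Gamma_F\subseteq\Gamma_K$ in which $\cF$ has relative measure greater than $1-1/(2D)$. Choose $\gamma_1,\dots,\gamma_s\in\cF\cap\Gamma_K$ generating $\Gal(F/K)$, and inside each $\gamma_i\Gamma_F$ a coset of some $\Gamma_{F_i}$ as in \eqref{dense}. Let $\Sigma$ consist of the places ramified in $F$ or in some $F_i$. Then $K'$ is linearly disjoint over $K$ from each of these fields.

The set $\gamma_0\Gamma_F\cap\Gamma_{K'}$ is a coset of $\Gamma_{FK'}$, and $\cF$ fills more than half of it. So every element of $\Gamma_{FK'}$ is a quotient of two elements of $\cF\cap\Gamma_{K'}$. Moreover $\cF\cap\Gamma_{K'}$ meets each $\gamma_i\Gamma_F$, so it generates $\Gamma_{K'}/\Gamma_{FK'}=\Gal(F/K)$.
\end{proof}

\subsection{Choosing primes}

An \emph{auxiliary prime} is a place $w\in\cP_0$ split completely in $K_0$, together with a decomposition group $\Gamma_w$ and elements $x_w,y_w\in\Gamma_w$. Here $x_w$ is an element of inertia mapping to the generator $\zeta$ of tame inertia, and $y_w$ is any lift of Frobenius.

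The objects below come with a finite set of auxiliary primes, their \emph{support}. We say that \emph{far} objects with a given property exist if, for every finite set of places $\Sigma$, there is one whose support avoids $\Sigma$. A property holds for all \emph{sufficiently far} objects if, for some $\Sigma$, it holds whenever the support avoids $\Sigma$.

Suppose that objects with disjoint supports can be added, and that $f$ is an additive function on them with values in a finite abelian group. The values taken by far objects then form a subgroup, which we call the group of \emph{recurrent values}. Every sufficiently far object has a recurrent value.

\begin{lem}\label{choose}
Let $K$ be ample, let $Z$ be a finite abelian group killed by $N$ and generated by $\bar R$, and let $\Lambda\subseteq\Hom(\Gamma_K,Z^*)$ be a finite subgroup. Every functional on $\Lambda$ has the form
\[\lambda\mapsto\sum_{w\in S}\lambda(y_w)(z_w)\]
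for far sets $S$ of auxiliary primes split in $K$, with elements $z_w\in\bar R$ which generate $Z$.
\end{lem}

\begin{proof}
The functionals $\lambda\mapsto\lambda(\gamma)(z)$, for $\gamma\in\cF\cap\Gamma_K$ and $z\in\bar R$, have trivial common kernel. So every functional is a sum of them, and each is realised by infinitely many primes. Adding $N$ primes with the same $\gamma$ and $z$ does not change the sum, so we can make every $z\in\bar R$ occur.
\end{proof}

\section{An invariant in degree three}

\subsection{Marked groups}

Let $T$ be a finite set of places containing those dividing $n\infty$ and those ramified in $K_0$. A \emph{marked group} is a finite group $E$ with a surjection onto $\Gamma_0$ and homomorphisms $\varphi_v:\Gamma_v\to E$ over $\Gamma_0$ for $v\in T$. It acts on $\mu_M$ through $\Gamma_0$. We write $H^i(E,T;-)$ for cohomology relative to the maps $\varphi_v$, defined by the mapping cone, and put
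\[\cH_N(E)=H^3(E,T;\mu_N).\]
This is a finite group. A relative cocycle consists of a $3$-cocycle $\omega$ on $E$ and $2$-cochains $\eta_v$ on $\Gamma_v$ with $d\eta_v=\varphi_v^*\omega$. We denote it simply by $\omega$. For a $2$-cochain $\kappa$ on $E$, the relative cocycle $d\kappa$ has $\eta_v=\varphi_v^*\kappa$.

\begin{defi}
A \emph{point} of $E$ is a homomorphism $\varphi:\Gamma\to E$ over $\Gamma_0$, together with
\begin{itemize}
\item for each $v\in T$, an element of $\ker(E\to\Gamma_0)$ conjugating $\varphi|_{\Gamma_v}$ to $\varphi_v$;
\item a finite set $S(\varphi)$ of auxiliary primes outside $T$, its support.
\end{itemize}
We require that $\varphi$ be unramified outside $T\cup S(\varphi)$, and that $\varphi(\Gamma_w)$ be abelian and killed by the level in use for $w\in S(\varphi)$. The point is \emph{Scholz} if $\varphi(y_w)=1$ for all $w\in S(\varphi)$.
\end{defi}

\subsection{Definition of the invariant}

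Let $w$ be auxiliary. The largest abelian quotient of $\Gamma_w$ killed by $M$ is $(\ZZ/M)^2$, with basis $x_w,y_w$. Call a cochain on $\Gamma_w$ at level $N$ \emph{standard} if it factors through $(\ZZ/N^2)^2$.

For $N\mid m$, the cohomology of $(\ZZ/m)^2$ with coefficients in $\ZZ/N$ is spanned by products of the two coordinate characters, each taken at most once, and of their integral Bocksteins. The Bocksteins become divisible by $N$ on $(\ZZ/mN)^2$. This has two consequences.
\begin{itemize}
\item A $3$-cocycle factoring through $(\ZZ/N)^2$ is the coboundary of a standard cochain.
\item A standard $2$-cocycle $\kappa$ is cohomologous on $\Gamma_w$ to a multiple of the cup product of the two characters. By the formula for the tame symbol, $\inv_w\kappa=\pm[\kappa](x_w,y_w)$ with a universal sign.
\end{itemize}
We normalise the local invariants so that this sign is a minus.

Let $\varphi$ be a point and $\omega$ a relative cocycle at level $N$. At each place $v$ we choose $\eta_v$ with $d\eta_v=\varphi^*\omega|_{\Gamma_v}$, as follows.
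\begin{itemize}
\item For $v\in T$, transport the given $\eta_v$ by the usual homotopy attached to the conjugating element.
\item For $w\in S(\varphi)$, take $\eta_w$ standard with $[\eta_w](x_w,y_w)=0$. This can be arranged by adding a bilinear cocycle.
\item At every other place, take $\eta_v$ unramified with values in $\mu_N$.
\end{itemize}
Since $H^3(\Gamma,\bar k^\times)=0$, we have $\varphi^*\omega=d\eta$ for some $\eta$ with values in $\bar k^\times$. Put
\begin{equation}\label{defI}
I_\varphi(\omega)=\sum_v\inv_v(\eta_v-\eta|_{\Gamma_v}).
\end{equation}
Almost all terms vanish, because $\eta$ is unramified with unit values at almost all places. The sum is independent of $\eta$ by global reciprocity. It is independent of the local choices and of the level by the facts above. It is also natural: $I_{f\varphi}(\omega)=I_\varphi(f^*\omega)$ for a homomorphism $f$ of marked groups. Taking $\eta=\varphi^*\kappa$ gives
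\begin{equation}\label{cob}
I_\varphi(d\kappa)=\sum_{w\in S(\varphi)}[\kappa]\bigl(\varphi(x_w),\varphi(y_w)\bigr).
\end{equation}
In particular, a Scholz point defines a functional $I_\varphi$ on $\cH_N(E)$.

\begin{rem}\label{absorb}
If $\varphi$ is unramified at $w\in S(\varphi)$, then removing $w$ from the support does not change $I_\varphi$. If $\varphi(y_w)=1$, we may instead move $w$ into $T$, with marking $\varphi|_{\Gamma_w}$. A relative cocycle then has a new component $\eta'_w$, and the invariant changes by $\inv_w(\eta'_w-\eta_w)$. This is zero if $\eta'_w$ factors through the cyclic group $\varphi(\Gamma_w)$.
\end{rem}

\subsection{Lifts and duality}

A \emph{base} is a marked group $E'$ together with a surjective point $\psi$ of empty support whose field $K$ is ample. Let $E\to E'$ be a surjection of marked groups with abelian kernel $Z$ killed by $N$. Let $\bar R$ be a generating subset of $Z$ which is stable under the action of $E'$ on $Z(-1)$.

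A \emph{lift} is a point $\varphi$ of $E$ lying over $\psi$, conjugating elements included, such that each $w\in S(\varphi)$ splits in $K$ and has \emph{label} $z_w=\varphi(x_w)$ in $\bar R$. We put
\[f_w=\varphi(y_w)\in Z,\qquad\tau(\varphi)=\sum_{w\in S(\varphi)}z_w\otimes f_w\in Z\otimes Z.\]
The lift is \emph{generating} if its labels generate $Z$. It is then surjective. By Lemma \ref{ample}, a sufficiently far generating Scholz lift makes $E$ into a base once its support is moved into $T$.

A \emph{twist} is a lift to $Z\rtimes E'$, marked through $E'$. It is a cocycle $a:\Gamma\to Z$ with trivialisations at the places of $T$. Twists with disjoint supports can be added, and $a\varphi$ is a lift if $S(a)$ and $S(\varphi)$ are disjoint. We write $\iota$ for the tautological $Z$-valued cocycle on a semidirect product with $Z$.

We use Poitou--Tate duality in the following form \cite[I.4, II.3]{Mil}. The cup product, followed by the trace given by \eqref{defI}, identifies $H^2(\Pi_T,T;Z)$ with the dual of $H^1(\Pi_T,Z^*)$. It also maps $H^1(\Pi_T,T;Z)$ onto the dual of $H^2(\Pi_T,Z^*)$.

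\begin{lem}\label{exist}
\begin{enumerate}
\item A labelled set $S$ of auxiliary primes outside $T$ and split in $K$ supports a twist if and only if $\sum_{w\in S}\lambda(y_w)(z_w)=0$ for all $\lambda\in H^1(\Pi_T,Z^*)$.
\item If $I_\psi$ kills the kernel of $\cH_N(E')\to\cH_N(E)$, then far generating lifts exist. In particular, far generating twists exist.
\item Given finitely many auxiliary primes $w\notin T$ split in $K$, there are far twists with arbitrarily prescribed values at these $y_w$.
\end{enumerate}
\end{lem}

\begin{proof}
The labels and a choice of elements $f_w\in Z$ give local lifts at the primes of $S$. The obstruction to a global lift inducing these and the $\varphi_v$ is a class in $H^2(\Pi_{T\cup S},T\cup S;Z)$, that is, a functional on $H^1(\Pi_{T\cup S},Z^*)$. By local duality, varying the $f_w$ changes it by an arbitrary functional which kills $H^1(\Pi_T,Z^*)$. Hence a lift with the given labels exists if and only if
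\[o(\lambda)\pm\sum_{w\in S}\lambda(y_w)(z_w)=0\qquad\text{for all }\lambda\in H^1(\Pi_T,Z^*),\]
where $o$ is the obstruction for $S=\emptyset$. For twists $o=0$, which gives (1).

By Lemma \ref{choose} the condition can be met if $o$ kills the kernel $H^1(E',Z^*)$ of restriction to $\Gamma_K$. For $\lambda$ in this kernel we have $o(\lambda)=\pm I_\psi(\lambda\cup\epsilon)$, where $\epsilon\in H^2(E',T;Z)$ is the class of the extension with its local splittings. As $\epsilon$ inflates to zero on $E$, we obtain (2).

For (3), add the given primes to $T$, marked by the prescribed unramified homomorphisms. The new obstruction kills $H^1(E',Z^*)$, because these classes are unramified at the added primes.
\end{proof}

Let $\theta$ be a $2$-cocycle on $\Pi_T$ with values in $Z^*$, such that $\theta(g,h)=0$ whenever $g\in\Gamma_K$. For a twist $b$, define $\langle\theta,b\rangle$ by applying \eqref{defI} to $\theta\cup b$. Here we take $\eta_w=0$ for $w\in S(b)$, and $\eta_v=\theta\cup t_v$ for $v\in T$, where $b|_{\Gamma_v}=dt_v$ is the given trivialisation. This pairing is additive in $b$.

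\begin{lem}\label{linear}
If $\langle\theta,b\rangle=0$ for all sufficiently far twists $b$, then $\theta$ is the coboundary of a cochain on $E'$.
\end{lem}

\begin{proof}
Twists of empty support show, by duality, that $\theta=d\xi$ on $\Pi_T$. Then $\xi(gh)=\xi(g)+\xi(h)$ for $g\in\Gamma_K$ and all $h$. Taking $\eta=\xi\cup b$ gives
\[\langle\theta,b\rangle=\pm\sum_{w\in S(b)}\xi(y_w)(z_w).\]
By Lemmas \ref{exist}(1) and \ref{choose}, the homomorphism $\xi|_{\Gamma_K}$ is the restriction of a cocycle on $\Pi_T$. Subtracting this cocycle makes $\xi$ vanish on $\Gamma_K$, and then $\xi$ factors through $E'$.
\end{proof}

\section{Lifting through an abelian kernel}

We keep the notation of \S3.3. Let $m,\pi:Z\rtimes E\to E$ be multiplication and projection, and put $\Delta=m^*-\pi^*$. By naturality and Remark \ref{absorb},
\begin{equation}\label{diff}
I_{a\varphi}(\omega)-I_\varphi(\omega)=I_{(a,\varphi)}(\Delta\omega).
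\end{equation}

\subsection{Cocycles vanishing on the kernel}

Let $\Omega$ be the group of relative cocycles on $E$ at level $N$ which vanish on $Z$. Choose a set-theoretic section $s:E'\to E$ with $s(1)=1$, and define $\nu:E\to Z$ by $\nu(z\,s(g))=z$. Let $\Omega_1$ be the group of relative cocycles at level $N^2$ of the form $\theta\cup\nu+\omega'$, where $\theta\in Z^2(E',Z^*)$ and $\omega'$ is a cochain on $E'$. Since $\Delta\nu=\iota$, for $\omega\in\Omega_1$ we have
\begin{equation}\label{first}
I_{a\varphi}(\omega)-I_\varphi(\omega)=\langle\theta,a\rangle.
\end{equation}

Let $c\in Z^1(E',\Bil(Z))$, and let $a,b$ be twists with disjoint supports. Write $\langle c\cup a,b\rangle$ for the invariant of $c\cup\iota_1\cup\iota_2$ at the point $(a,b,\psi)$ of $Z^2\rtimes E'$. It is additive in $a$ and in $b$. If $b$ is trivial at the primes of $S(a)$, it is the pairing of Lemma \ref{linear} for the set $T\cup S(a)$. For $B\in\Bil(Z)$, formula \eqref{cob} gives
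\begin{equation}\label{recip}
\langle dB\cup a,b\rangle=\sum_{w\in S(a)}B(z_w,b(y_w))-\sum_{w\in S(b)}B(a(y_w),z_w).
\end{equation}

\begin{lem}\label{ss}
For each $\omega\in\Omega$ there is $c_\omega\in Z^1(E',\Bil(Z))$ such that
\[\bigl(I_{(a+b)\varphi}-I_{a\varphi}-I_{b\varphi}+I_\varphi\bigr)(\omega)=\langle c_\omega\cup a,b\rangle\]
whenever $\varphi$, $a$ and $b$ have disjoint supports. If $c_\omega=0$, then $\omega-d\kappa\in\Omega_1$ for some $\kappa$ at level $N^2$ which vanishes on $Z$.
\end{lem}

\begin{proof}
Cochains vanishing on $Z$ compute the relative cohomology $H^*(E,Z;\mu_N)$. Its Hochschild--Serre spectral sequence has
\[E_2^{i,j}=H^i\bigl(E',\{1\};H^j(Z,\mu_N)\bigr).\]
This group is zero for $i=0$, is the group of $1$-cocycles for $i=1$, and is ordinary cohomology for $i\ge2$. So $\omega$ has a leading term in $Z^1(E',H^2(Z,\mu_N))$. Up to sign, $c_\omega$ is its image under the commutator map $H^2(Z,\mu_N)\to\Bil(Z)$.

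Let $D$ be the second difference of $\omega$, a cocycle on $Z^2\rtimes E$. It vanishes on the normal subgroup $Z\times Z\times Z$ and on both subgroups $Z\rtimes E$. The last two subgroups are the images of commuting idempotent endomorphisms, so the cochains vanishing on them form a direct summand. In the spectral sequence of this summand over $E'$, the K\"unneth formula shows that the rows $j<2$ are zero and that the row $j=2$ has coefficients $\Bil(Z)$. A class of degree $3$ is therefore determined by its leading term in $Z^1(E',\Bil(Z))$.

The second difference of a class in $H^2(Z,\mu_N)$ is its commutator. Hence $D=c_\omega\cup\iota_1\cup\iota_2+d\kappa$, with $\kappa$ vanishing on all three subgroups. The formula now follows from \eqref{cob}.

If $c_\omega=0$, the leading term of $\omega$ has values in $\Ext(Z,\mu_N)$, which maps to zero in $\Ext(Z,\mu_{N^2})$. At level $N^2$ the leading term is then the class of some $\theta\in Z^2(E',Z^*)$ with $d_2\theta=0$. Up to sign, $d_2$ is cup product with the extension class $d\nu$ \cite{HS}. So there is a cocycle $\theta\cup\nu+\omega'$ with the same leading term as $\omega$. The class of the difference in $H^3(E,Z;\mu_{N^2})$ is inflated from $E'$, which proves the last assertion.
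\end{proof}

\begin{prop}\label{quadratic}
Let $\beta$ be a functional on $\cH_{N^2}(E)$ which induces $I_\psi$ on $\cH_{N^2}(E')$. Let $\tau_0\in Z\otimes Z$ have trivial image in $\bigwedge^2Z$. Then there are far generating lifts $\varphi$ with $\tau(\varphi)=\tau_0$ and $I_\varphi=\beta$ on $\Omega$.
\end{prop}

\begin{proof}
\emph{Step 1: the group $\Omega_1$.} Lemma \ref{exist}(2) gives a far generating lift $\varphi$. Suppose that $\omega\in\Omega_1$ has $\theta=d\xi$. Then $\omega-d(\xi\cup\nu)$ is inflated from $E'$, and $\xi\cup\nu$ vanishes on $Z$, so $I_\varphi(\omega)=\beta(\omega)$. Thus on $\Omega_1$ the functional $\beta-I_\varphi$ depends only on the class of $\theta$ in $H^2(E',Z^*)$.

By Lemma \ref{linear}, every functional on this group is a recurrent value of $a\mapsto\langle\,\cdot\,,a\rangle$. By \eqref{first} we may therefore assume that $I_\varphi=\beta$ on $\Omega_1$.

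\emph{Step 2: a group of attainable values.} For twists $a$ avoiding $S(\varphi)$, put
\[Q(a)=\bigl((I_{a\varphi}-I_\varphi)|_\Omega,\ \tau(a\varphi)-\tau(\varphi)\bigr).\]
This takes values in a finite abelian group, since the $\eta_v$ matter only modulo coboundaries. For twists with disjoint supports put $X(a,b)=Q(a+b)-Q(a)-Q(b)$. A character of the group of values is given by a pair $p=(\omega,B)\in\Omega\times\Bil(Z)$. Let $B^t$ denote the transpose of $B$. Lemma \ref{ss} and \eqref{recip} give
\begin{align}
pX(a,b)&=\langle c_\omega\cup a,b\rangle+\sum_{w\in S(a)}B(z_w,b(y_w))+\sum_{w\in S(b)}B(z_w,a(y_w))\notag\\
&=\langle(c_\omega-dB^t)\cup a,b\rangle+\sum_{w\in S(a)}(B+B^t)(z_w,b(y_w)).\label{cross}
\end{align}
In particular $X$ is additive in each variable.

Take twists $a_1,\dots,a_s$, and a finite set $\Sigma$ containing their supports and $S(\varphi)$. Let $\cA$ be the set of twists $b$ which avoid $\Sigma$ and satisfy $\ell(b)=0$, where $\ell(b)=(X(a_i,b))_i$. Choose these data so that $V=Q(\cA)$ is minimal. Then enlarging the data does not change $V$.

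Given $a\in\cA$, every element of $V$ is therefore $Q(b)$ for some far $b\in\cA$ with $X(a,b)=0$. As $a+b\in\cA$, the set $V$ is a subgroup. It suffices to prove that
\[t=\bigl((\beta-I_\varphi)|_\Omega,\ \tau_0-\tau(\varphi)\bigr)\]
lies in $V$. So let $p=(\omega,B)$ kill $V$; we show that $p(t)=0$.

\emph{Step 3: the characters which kill $V$.} We have $pX(a,b)=0$ for $a,b\in\cA$ with disjoint supports. So for $a\in\cA$, the recurrent values of $b\mapsto(\ell(b),pX(a,b))$ form the graph of a character $\chi_a$ of the group of recurrent values of $\ell$. This character is additive in $a$.

By the pigeonhole principle, among sufficiently many generating twists with disjoint supports avoiding $\Sigma$, some non-empty sum lies in $\cA$. Among sufficiently many such sums, some non-empty sum $a$ has $\chi_a=0$. This twist $a\in\cA$ is generating, and $pX(a,b)=0$ for all sufficiently far $b$. We use this in three ways.

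First take $b$ trivial at $S(a)$. By \eqref{cross} and Lemma \ref{linear}, the cocycle $(c_\omega-dB^t)\cup a$ is inflated from $E'$. It therefore vanishes when its second argument lies in $\Gamma_K$. As $a(\Gamma_K)=Z$, we get
\begin{equation}\label{cB}
c_\omega=dB^t.
\end{equation}
Next, the values $b(y_w)$ for $w\in S(a)$ are arbitrary by Lemma \ref{exist}(3). So \eqref{cross} gives $B+B^t=0$. Finally, replace $y_w$ by $y_wx_w$ at one prime $w\in S(a)$. The new twist still lies in $\cA$, and $Q$ changes by $(0,z_w\otimes z_w)$. Hence $B(z_w,z_w)=0$. As the labels generate $Z$, the form $B$ is alternating.

Choose a cochain $\kappa$ on $E$ whose restriction to $Z$ is a bilinear cocycle with $[\kappa]=B$, and put $\omega_1=\omega+d\kappa\in\Omega$. By \eqref{cob}, every lift $\varphi'$ satisfies $I_{\varphi'}(\omega_1)=I_{\varphi'}(\omega)+B(\tau(\varphi'))$. So $(\omega_1,0)$ also kills $V$, and \eqref{cB} applied to this pair gives $c_{\omega_1}=0$. By Lemma \ref{ss} and Step 1 we have $I_\varphi(\omega_1)=\beta(\omega_1)=\beta(\omega)$. Since $B(\tau_0)=0$, this says that $p(t)=0$.
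\end{proof}

\subsection{Making a lift Scholz}

The next proposition, with $h_w=-f_w$, turns a lift $\varphi$ with $\tau(\varphi)=0$ into a Scholz lift $b\varphi$.

\begin{prop}\label{parallel}
Let $\varphi$ be a sufficiently far generating lift, with support $S$ and field $K'$. Let $h_w\in Z$, for $w\in S$, satisfy $\sum_w z_w\otimes h_w=0$. Then there are far generating Scholz twists $b$, supported at primes split in $K'$, with $b(y_w)=h_w$ for all $w\in S$.
\end{prop}

\begin{proof}
\emph{Step 1: a set of similar primes.} Choose a finite set $T_1\supseteq T$ such that the ring of $T_1$-integers of $K$ is principal. Choose a generator $\pi_u$ of each of its primes $u$. Let $\chi_\alpha:\Gamma_K\to\ZZ/N$ be the Kummer character of $\alpha$, and let $[\alpha/u]$ be its value on the Frobenius at $u$. By Hilbert reciprocity, if $\pi_1,\pi_2$ generate distinct primes $u_1,u_2$, then
\begin{equation}\label{hilbert}
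[\pi_1/u_2]-[\pi_2/u_1]\text{ depends only on the images of }\pi_1,\pi_2\text{ in }\prod_{v\mid T_1}K_v^\times/K_v^{\times N}.
\end{equation}

Consider the primes $u$ lying over members of $\cP_0$ which split in $K$. Partition them according to the image of $\pi_u$ in this product and the symbols $[\sigma\pi_u/u]$ for $1\ne\sigma\in\Gal(K/k)$. There are finitely many parts, so some part $\cQ$ has $\Fr(\cQ)\ne\emptyset$. Write $s_\sigma$ for the common value of $[\sigma\pi_u/u]$ on $\cQ$, and put $s_1=0$.

Choose a coset of some $\Gamma_F$ in which $\Fr(\cQ)$ has relative measure greater than $1-1/(2|Z|)$. We require $S$ to avoid $T_1$ and the places ramified in $F$. Then $\Gal(FK'/K)=\Gal(F/K)\times Z$. As in Lemma \ref{ample}, every element of $\Gamma_{FK'}$ is a quotient of two elements of $\Fr(\cQ)\cap\Gamma_{K'}$.

\emph{Step 2: the conditions at $S$.} Let $Y$ be the kernel of the surjection $(\ZZ/N)^S\to Z$ given by the labels. The sequence $Y\otimes Z\to Z^S\to Z\otimes Z$ is exact. So there are $t_{z,w}\in\ZZ/N$, for $z\in\bar R$ and $w\in S$, such that
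\[h_w=\sum_z t_{z,w}z,\qquad\sum_w t_{z,w}z_w=0.\]
We also write $w$ for the place of $K$ determined by $\Gamma_w$. Let $K''$ be obtained from $K$ by adjoining $N$th roots of $\pi_{w'}$ for all places $w'$ above $S$. Define $\gamma_z\in\Gal(K''/K)$ by $\chi_{\pi_w}(\gamma_z)=t_{z,w}$ for $w\in S$, and $\chi_{\pi_{w'}}(\gamma_z)=0$ for the other $w'$.

If $\sum m_{w'}\chi_{\pi_{w'}}$ factors through $\Gal(FK'/K)$, then evaluating at $x_w$ gives $m_w=\lambda(z_w)$ for a homomorphism $\lambda:Z\to\ZZ/N$. Such a character kills $\gamma_z$. Hence $\gamma_z$ lifts to $\Gamma_{FK'}$, so it is the image of $\rho_z\rho_z'^{-1}$ for some $\rho_z,\rho'_z\in\Fr(\cQ)\cap\Gamma_{K'}$.

\emph{Step 3: choosing the primes.} For each $z\in\bar R$ in turn we choose a block $U_z$ of $N$ members of $\cQ$. All chosen primes lie over distinct, arbitrarily large primes of $k$. We impose two conditions.
\begin{itemize}
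\item One member of $U_z$ has Frobenius $\rho_z$ in $K'K''/K$, and the others have Frobenius $\rho'_z$.
\item If $u$ is chosen before $u'$, then $[\sigma\pi_u/u']=s_\sigma$ for all $\sigma\in\Gal(K/k)$.
\end{itemize}
To see that this is possible, fix in advance a coset as in \eqref{dense} inside each open set defined by the first condition, with $D=N^{N|\bar R|[K:k]}$. Use only primes unramified in the fields defining these cosets. The Kummer extension in the second condition has Galois group generated by inertia at the conjugates of earlier primes. It is thus disjoint from those fields, and the second condition cuts out a subcoset of index at most $D$.

Apply \eqref{hilbert} to the pairs $(\sigma\pi_u,\pi_{u'})$ and $(\sigma\pi_u,\pi_u)$. For $\sigma\ne1$ this gives $[\pi_{u'}/\sigma u]=[\pi_u/\sigma u]$. Hence $[\sigma\pi_{u'}/u]=s_\sigma$ for all $\sigma\ne1$ and all chosen $u,u'$, in either order. Also, by \eqref{hilbert}, for $u\neq u'$ the symbol $[\pi_{u'}/u]$ depends only on which of the two was chosen first.

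\emph{Step 4: the twist.} Put $\alpha_z=\prod_{u\in U_z}\pi_u$ and
\[b=\sum_{z\in\bar R}\operatorname{Cor}_{K/k}(\chi_{\alpha_z}z).\]
Each $\alpha_z$ is an $N$th power at all places above $T_1$, so the class of $b$ is trivial at $T_1$. On $\Gamma_K$, the cocycle $b$ is the sum of the terms $\chi_{\alpha_z}z$ and of multiples of $\chi_{\sigma\alpha_z}\sigma z$ for $\sigma\ne1$.

Let $u\in U_z$. Unless $\sigma=1$ and $z'=z$, the symbol $[\sigma\alpha_{z'}/u]$ is a sum of $N$ equal terms, so it vanishes. Thus $b|_{\Gamma_u}=\chi_{\alpha_z}z$. This gives $b(x_u)=z$, and we choose $y_u$ in the kernel of $\chi_{\alpha_z}$. So $b$ is a generating Scholz twist.

Finally, for $w'$ above $S$, \eqref{hilbert} gives
\[[\alpha_z/w']=\sum_{u\in U_z}[\pi_{w'}/u]=\chi_{\pi_{w'}}(\gamma_z).\]
Hence $b(y_w)=\sum_z t_{z,w}z=h_w$.
\end{proof}

\begin{lem}\label{unchanged}
Let $\varphi$ and $b$ be as in Proposition \ref{parallel}. Let $\kappa$ be a $2$-cochain on $Z\rtimes E$ which vanishes on $E$, and suppose that $d\kappa$ vanishes on $Z\times Z$. Then $I_{(b,\varphi)}(d\kappa)=0$.
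\end{lem}

\begin{proof}
The form $[\kappa]$ is bilinear on $Z\times Z$, and zero on the second factor. The primes of $b$ contribute nothing to \eqref{cob}. Those of $\varphi$ contribute $\sum_w[\kappa]((0,z_w),(h_w,0))$, which vanishes since $\sum_w z_w\otimes h_w=0$.
\end{proof}

\section{Prescribing the invariant}

\subsection{The degree filtration}

For a base $E'$ and a module $Z$ as above, put
\[\tH_N(E')=\ker\bigl(H^3(Z\rtimes E',\mu_N)\to H^3(E',\mu_N)\bigr).\]
We represent its classes by cocycles vanishing on $E'$, with all $\eta_v=0$. Then
\[\cH_N(Z\rtimes E')=\cH_N(E')\oplus\tH_N(E'),\]
and each Scholz twist $a$ defines a functional $I_a$ on $\tH_N(E')$.

Write the elements of $Z\rtimes(Z\rtimes E')$ as $(b,a,g)$, and let $q(b,a,g)=(b,g)$. The \emph{cross-effect} of $\theta\in\tH_N(E')$ is
\[\delta\theta=\Delta\theta-q^*\theta\in\tH_N(Z\rtimes E').\]
Informally, $\delta\theta(a,b)=\theta(a+b)-\theta(a)-\theta(b)$.

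A sufficiently far generating Scholz twist $a$ makes $Z\rtimes E'$ into a base, which we call the \emph{enlargement} of $E'$ by $a$. If $b$ is a Scholz twist over the enlargement, then $b$ and $a+b$ are Scholz twists over $E'$. By \eqref{diff} and Remark \ref{absorb},
\begin{equation}\label{add}
I_{a+b}(\theta)=I_a(\theta)+I_b(\theta)+I_b(\delta\theta).
\end{equation}

Put $F_0=0$ and $F_d\tH_N(E')=\{\theta:\delta\theta\in F_{d-1}\tH_N(Z\rtimes E')\}$. This filtration is increasing, and is preserved by inflation and restriction in $E'$. We have $F_3\tH_N=\tH_N$. Indeed, $\delta^3\theta$ lies in the summand of $H^3(Z^4\rtimes E',\mu_N)$ consisting of classes which vanish when any one factor $Z$ is removed. The corresponding summand of $H^j(Z^4,\mu_N)$ is zero for $j<4$ by the K\"unneth formula, so $\delta^3\theta=0$.

\begin{lem}\label{primitive}
Let $\theta\in F_1\tH_N(E')$. If $I_b(\theta)=0$ for all sufficiently far generating Scholz twists $b$, then $\theta$ is zero at level $N^2$.
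\end{lem}

\begin{proof}
Suppose first that $\theta$ has a representative which also vanishes on $Z$, and fix one. Let $a$ be a sufficiently far generating twist, and let $b$ be any sufficiently far twist given by Proposition \ref{parallel} for $a$. Since $\delta\theta$ is a coboundary, Lemma \ref{unchanged} gives
\begin{equation}\label{same}
I_{a+b}(\theta)=I_a(\theta)+I_b(\theta)=I_a(\theta).
\end{equation}
Let $\beta$ be any functional on $\tH_{N^2}(E')$. Proposition \ref{quadratic}, applied to $I_\psi\oplus\beta$, provides $a$ with $\tau(a)=0$ and $I_a(\theta)=\beta(\theta)$. We can choose $b$ so that $a+b$ is Scholz. Then \eqref{same} gives $\beta(\theta)=0$, as required.

It remains to prove that the class of $\theta|_Z$ is zero. As $\delta\theta=0$, we have
\begin{equation}\label{additive}
(f+g)^*(\theta|_Z)=f^*(\theta|_Z)+g^*(\theta|_Z)
\end{equation}
in cohomology for any two homomorphisms $f,g$ from a group to $Z$. It therefore suffices to treat the restriction to a cyclic subgroup $\langle z\rangle$, say of order $e$.

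Let $\widetilde Z=(\ZZ/N^2)[\bar R](1)$, with its basis as the set of labels. This $E'$-module surjects onto $Z$; let $J$ be the kernel and $\tilde\theta$ the pull-back of $\theta$. The class of $\tilde\theta$ is zero on each cyclic factor $\ZZ/N^2$, as in \S3.2. By \eqref{additive} we then have $\tilde\theta|_{\widetilde Z}=d\kappa$. Extend $\kappa$ to $\widetilde Z\rtimes E'$ through the first coordinate. Then $\tilde\theta-d\kappa$ vanishes on $\widetilde Z$ and satisfies the hypotheses of the lemma at level $N^2$. So \eqref{same} holds for it.

On $\widetilde Z$, the cocycle $d\kappa$ is zero whenever one of its arguments lies in $J$. Expanding
\[d\kappa(g,g',h)-d\kappa(g,h,g')+d\kappa(h,g,g')\]
shows that $[\kappa]$ is bilinear on $\widetilde Z\times J$.

Let $\tilde z$ lift $z$. By Proposition \ref{quadratic} there is a far generating $\widetilde Z$-valued twist $a$ with
\[I_a(\tilde\theta-d\kappa)=0,\qquad\tau(a)=\tilde z\otimes e\tilde z.\]
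Write $\tilde z=\sum_w c_wz_w$ in terms of its labels, and put $j_w=c_we\tilde z\in J$. Then $\sum_w z_w\otimes(j_w-f_w)=0$, so Proposition \ref{parallel} gives $b$ with $(a+b)(y_w)=j_w$ for $w\in S(a)$. The image of $a+b$ in $Z$ is a generating Scholz twist. By \eqref{same} and \eqref{cob},
\[0=I_{a+b}(\tilde\theta)=I_{a+b}(d\kappa)=\sum_w[\kappa](z_w,j_w)=[\kappa](\tilde z,e\tilde z)=\sum_{i=0}^{e-1}\theta(z,iz,z).\]
The last equality holds because the sum $\sum_i d\kappa(\tilde z,i\tilde z,\tilde z)$ telescopes. The right-hand side is the value of $\theta$ on a generator of $H_3(\langle z\rangle,\ZZ)$. Hence the class of $\theta$ on $\langle z\rangle$ is zero.
\end{proof}

\subsection{The invariants of Scholz twists}

\begin{prop}\label{split}
For every $d\ge0$ and level $N$ there is a level $N'$, depending only on $d$ and $N$, with the following property. For every base $E'$, every $Z$ killed by $N$ and every functional $\beta$ on $\tH_{N'}(E')$, there are far generating Scholz twists $a$ with $I_a=\beta$ on $F_d\tH_N(E')$.
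\end{prop}

\begin{proof}
For $d=0$ we only need far generating Scholz twists to exist, and Proposition \ref{parallel} provides them. Let $d\ge1$. Let $N_1$ be a level divisible by $N^2$ and by the level attached to $(d-1,N)$. Let $N'$ be the level attached to $(d-1,N_1)$. By induction choose a far $a_0$ with $I_{a_0}=\beta$ on $F_{d-1}\tH_{N_1}(E')$.

Let $E''$ be obtained from $E'$ by successive enlargements, the first being by $a_0$, and let $\Sigma$ be a finite set of places. Let $\cA$ be the set of generating Scholz twists over $E''$ which avoid $\Sigma$ and whose invariant kills $F_{d-1}\tH_N(E'')$. It is non-empty by induction. Let $V$ be the set of functionals which its members induce on $F_d\tH_N(E')$.

Choose $E''$ and $\Sigma$ so that $V$ is minimal. Further enlargement of either then does not change $V$. Take $\Sigma$ so large that every member of $\cA$ defines an enlargement. Given $a\in\cA$, every element of $V$ is attained by a twist $b$ over the enlargement by $a$ whose invariant kills $F_{d-1}$. By \eqref{add}, the twist $a+b$ lies in $\cA$ and induces $I_a+I_b$. So $V$ is a subgroup.

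We claim that any $\theta\in F_d\tH_N(E')$ killed by $V$ lies in $F_{d-1}\tH_{N_1}(E')$. As $E'$ is a retract of $E''$, it suffices to prove this after inflation to $E''$. For $d=1$ this is Lemma \ref{primitive}.

Let $d\ge2$ and fix $a\in\cA$. Let $\beta'$ be any functional on $\tH_{N_1}(Z\rtimes E'')$ which kills $q^*\theta'$ and $\delta\theta'$ for all $\theta'\in F_{d-1}\tH_N(E'')$. By induction there is a far $b$ over the enlargement by $a$ with $I_b=\beta'$ on $F_{d-1}\tH_N(Z\rtimes E'')$. Then $b$ and $a+b$ lie in $\cA$, so \eqref{add} gives $\beta'(\delta\theta)=0$. As $\beta'$ was arbitrary, at level $N_1$ we have
\[\delta\theta=q^*\theta_1+\delta\theta_2\qquad\text{for some }\theta_1,\theta_2\in F_{d-1}\tH_N(E'').\]
Restricting to the subgroup of elements $(b,0,g)$ gives $\theta_1=0$ at that level. So $\theta-\theta_2\in F_1\tH_{N_1}(E'')$, and the claim follows.

By the claim, $\beta-I_{a_0}$ kills every class in $F_d\tH_N(E')$ which $V$ kills. It therefore lies in $V$, and is induced by some far $b\in\cA$. By \eqref{add}, the twist $a_0+b$ has the required invariant.
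\end{proof}

\subsection{The inductive step}

\begin{thm}\label{step}
For every level $N$ there is a level $N'$, depending only on $N$, with the following property. Let $E\to E'$, $Z$, $\bar R$ and $\psi$ be as in \S3.3. Let $\beta$ be a functional on $\cH_{N'}(E)$ which induces $I_\psi$ on $\cH_{N'}(E')$. Then there are far generating Scholz lifts $\varphi$ with $I_\varphi=\beta$ on $\cH_N(E)$.
\end{thm}

\begin{proof}
Let $N_1$ be the level attached to $(3,N)$ by Proposition \ref{split}, and put $N'=N_1^2$. Apply Proposition \ref{quadratic} at level $N_1$ with $\tau_0=0$ to obtain a lift $\varphi_0$. Then apply Proposition \ref{parallel} to obtain a Scholz lift $\varphi_1=b\varphi_0$.

Let $\omega$ lie in the kernel of $\Delta:\cH_{N_1}(E)\to\tH_{N_1}(E)$. The restriction of $\Delta\omega$ to the first factor $Z$ is $\omega|_Z$, so $\omega$ has a representative vanishing on $Z$. By \eqref{diff} and Lemma \ref{unchanged},
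\[I_{\varphi_1}(\omega)=I_{\varphi_0}(\omega)=\beta(\omega).\]
Hence $\beta-I_{\varphi_1}=\beta_1\circ\Delta$ on $\cH_{N_1}(E)$, for some functional $\beta_1$ on $\tH_{N_1}(E)$.

Now regard $(E,\varphi_1)$ as a base. Proposition \ref{split} gives a far Scholz twist $a$ over it with $I_a=\beta_1$ on $\tH_N(E)$. Then $a\varphi_1$ is a generating Scholz lift of $\psi$, and its invariant on $\cH_N(E)$ is $I_{\varphi_1}+I_a\circ\Delta=\beta$.
\end{proof}

\section{Strong approximation}

Put $E=\cE\times_{\Gal(L/k)}\Gamma_0$ and $E_i=E/G_i$, so that $E_0=\Gamma_0$ and $E_r=E$. Put $N_r=n$, and let $N_i$ be the level attached to $N_{i+1}$ by Theorem \ref{step}. As $r\le\log_2n$, all the levels we use are bounded in terms of $n$.

\subsection{The Brauer group}

Consider the finitely many pairs $(\omega,\kappa)$ at level $N_0$ in which $\omega$ is a $3$-cocycle on $\Gamma_0$ and $\kappa$ is a $2$-cochain on $E$ with $d\kappa=\omega$. For each pair choose a cochain $\eta$ on $\Gamma$ with values in $\bar k^\times$ and $d\eta=\omega$. The classes $\kappa-\eta$ generate a finite subgroup $\mathcal B$ of $H^2(\widetilde\cE,\bar k^\times)$. Put $\mathcal B_0=\mathcal B\cap\Br_{R,\cP}$.

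Choose a finite set of places $T_0$, containing those dividing $n\infty$ and those ramified in $K_0$, such that for $v\notin T_0$ every $\eta$ is unramified with unit values at $v$ and $\mathcal B_0$ vanishes on $W_v$.

\begin{proof}[Proof of Theorem \ref{embedding}]
We may assume that $T\supseteq T_0$. Then the functional
\[\alpha\mapsto\sum_{v\in T}\inv_v\alpha(\varphi_v)\]
on $\mathcal B$ kills $\mathcal B_0$. We now argue as in Harari's formal lemma \cite{Har94}. Consider the functionals on $\mathcal B$ which are given by evaluation at an element of $W_v$ for infinitely many $v$. By definition their common kernel is $\mathcal B_0$, so they generate its annihilator. After adding finitely many places to $T$, with new local solutions $\varphi_v\in W_v$, we may therefore assume that the displayed functional is zero on all of $\mathcal B$.

Mark $E$ by the $\varphi_v$, and let $\psi_0:\Gamma\to\Gamma_0$ be the canonical map. Then $(E_0,\psi_0)$ is a base. An element of the kernel of $\cH_{N_0}(E_0)\to\cH_{N_0}(E)$ is represented by $(\omega,(\varphi_v^*\kappa)_v)$ for one of our pairs. By \eqref{defI} its invariant is
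\[\sum_{v\in T}\inv_v(\kappa-\eta)(\varphi_v)=0.\]
So there is a functional $\beta_0$ on $\cH_{N_0}(E)$ which induces $I_{\psi_0}$.

Suppose that, after enlarging $T$, we have a marking of $E$, a base $(E_i,\psi_i)$ and a functional $\beta_i$ on $\cH_{N_i}(E)$ which induces $I_{\psi_i}$. Let $\bar R$ be the image of $R\cap G_i$ in $Z=G_i/G_{i+1}$. It generates $Z$ because $R$ is layered. Theorem \ref{step} gives a far generating Scholz lift $\psi_{i+1}$ to $E_{i+1}$ whose invariant on $\cH_{N_{i+1}}(E_{i+1})$ is induced by $\beta_i$.

Move the support $S$ of $\psi_{i+1}$ into $T$. By Lemma \ref{ample}, $(E_{i+1},\psi_{i+1})$ is a base. For $w\in S$, lift the label $z_w$ to $g_w\in R\cap G_i$, and mark $E$ by
\[\varphi_w(x_w)=g_w,\qquad\varphi_w(y_w)=1.\]
This local solution lies in $W_w$. A relative cocycle $\omega$ on $E$ at level $N_{i+1}$ now has further components $\eta'_w$. Let $\eta_w$ be a standard cochain with $d\eta_w=\varphi_w^*\omega$ and $[\eta_w](x_w,y_w)=0$, and put
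\[\beta_{i+1}(\omega)=\beta_i(\omega)+\sum_{w\in S}\inv_w(\eta'_w-\eta_w),\]
where $\beta_i$ ignores the new components. This kills coboundaries, since $[\kappa](g_w,1)=0$ for every $\kappa$. By Remark \ref{absorb} it induces $I_{\psi_{i+1}}$, so the induction continues.

We end with a surjection $\psi_r:\Gamma\to E$. It is conjugate under $G$ to $\varphi_v$ at every place of the enlarged set $T$, and is unramified elsewhere. At each place added to the original set we have $\varphi_v\in W_v$. The composite of $\psi_r$ with $E\to\cE$ is the required solution.
\end{proof}

\subsection{Proof of Corollary \ref{shaf}}

For (1), apply Theorem \ref{embedding} to the trivial local homomorphisms. For (2), note that the proof above used orthogonality to $\mathcal B_0$ only, and that $\mathcal B_0$ and $T_0$ do not depend on the local solutions. Take the trivial homomorphism at every place where nothing is prescribed. Since $\mathcal B_0$ vanishes on $W_v$ for $v\notin T_0$, this family pairs with $\mathcal B_0$ in the same way as the trivial global homomorphism. It is therefore orthogonal to $\mathcal B_0$. \qed

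\end{document}
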